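\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{Step}{Step}
\numberwithin{equation}{section}

\newcommand{\sX}{{\mathscr X}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sU}{{\mathscr U}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sH}{{\mathscr H}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\B}{{\mathbf B}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\sm}{{\mathrm{sm}}}
\newcommand{\ev}{{\mathrm{ev}}}
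\newcommand{\CH}{{\mathrm{CH}}}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title[$R$-equivalence and zero-cycles with bad reduction]{Specialization of $R$-equivalence and zero-cycles for rationally connected varieties with bad reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $R$-equivalence classes and the Chow group of zero-cycles of a smooth projective rationally connected variety over $k((t))$ coincide with those of the logarithmic special fiber of any normal crossings model. Here $k$ is an arbitrary field of characteristic~$0$. This extends Koll\'ar's specialization theorem from good to arbitrary reduction. The result also holds for log smooth models in large residue characteristic, in particular over $p$-adic fields. We derive it from an analytic statement: two rational points on a common non-archimedean disc are $R$-equivalent.
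\end{abstract}

\maketitle

\section{Introduction}

The arithmetic of a variety over a discretely valued field is usually studied by reduction to the residue field. Let $\sO$ be a complete discrete valuation ring with uniformizer~$t$, fraction field $K$ and residue field $k$. This article addresses the following problem.

\begin{question}
\label{quest}
Let $X$ be a smooth projective separably rationally connected variety over $K$. Can one compute the set $X(K)/R$ of $R$-equivalence classes and the Chow group $\CH_0(X)$ from the reduction of $X$?
\end{question}

If $Y$ is the special fiber of a projective model of $X$, there are specialization maps
\begin{equation}
\label{naive}
X(K)/R\to Y(k)/R\qquad\text{and}\qquad \CH_0(X)\to\CH_0(Y)
\end{equation}
(see \cite{Mad} and \cite[\S 20.3]{Ful}). The fundamental result is Koll\'ar's \cite[Theorem~2]{Kol04}: if $Y$ is smooth and separably rationally connected, the first map is bijective, and so is the second when $k$ is perfect. It was preceded by work of Koll\'ar and Szab\'o \cite{KS} for finite~$k$. Related results for finite groups and for reductive groups are due to Moret-Bailly \cite{MB} and Gille \cite{Gil}.

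The case of bad reduction has remained open. Over a local field, the set $X(K)/R$ is finite \cite{Kol99}, by a compactness argument that does not describe it. In general it can be infinite (see \cite[Example~5]{Kol04}). For zero-cycles there are the restriction isomorphisms of Saito--Sato \cite{SS}, Kerz--Esnault--Wittenberg \cite{KEW} and Binda--Krishna \cite{BK}, which have finite coefficients invertible in $k$; see also \cite{Lud}. When $k$ is algebraically closed of characteristic~$0$, one has $\CH_0(X)=\Z$ by \cite{Tia} and \cite{IHC}.

The maps \eqref{naive} cannot be the answer. Example~\ref{example} exhibits a strictly semistable family of rational surfaces for which $X(K)/R$ has four elements and $Y(k)/R$ only one. We show that the only missing information is the logarithmic structure of $Y$.

Write $Y^\dagger$ for the special fiber with this structure, and $Y^\sm$ for the smooth locus of~$Y$. A \emph{log curve} on $Y^\dagger$ is a log morphism $C^\dagger\to Y^\dagger$, where $C$ is the special fiber of a normal crossings model of a curve $\Gamma$ over $K$. It is not assumed to come from a morphism $\Gamma\to X$. Log curves with $\Gamma=\P^1_K$ generate an equivalence relation $R^\dagger$ on $Y^\sm(k)$, and arbitrary log curves define a group $\CH_0(Y^\dagger)$. The precise definitions are in \S\ref{seclog}.

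\begin{thm}
\label{th1}
Assume that $k$ has characteristic $0$. Let $X$ be a smooth projective rationally connected variety over $K$. For any regular projective model of $X$ whose special fiber $Y$ has strict normal crossings support, the specialization maps
\begin{equation}
\label{logsp}
X(K)/R\to Y^\sm(k)/R^\dagger\qquad\text{and}\qquad\CH_0(X)\to\CH_0(Y^\dagger)
\end{equation}
are bijective.
\end{thm}

Such models exist by Hironaka's theorem. Theorem~\ref{th1} therefore answers Question~\ref{quest} in residue characteristic~$0$, for every $X$ and every $k$, with integral coefficients. One consequence can be stated without log geometry.

\begin{cor}
\label{cor1}
Let $\sX$ and $\sX'$ be models, as in Theorem~\ref{th1}, of two rationally connected varieties $X$ and $X'$. An $\sO$-isomorphism between $\sX$ and $\sX'$ modulo $t^2$ induces a bijection $X(K)/R\simeq X'(K)/R$ and an isomorphism $\CH_0(X)\simeq\CH_0(X')$.
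\end{cor}

In positive residue characteristic we need a hypothesis on $X$. We call $X$ \emph{tame} if any two of its points, over any complete extension of $K$, become $R$-equivalent after a tamely ramified extension. This is automatic in residue characteristic~$0$. It also holds in Koll\'ar's situation, and for the members of any bounded family outside finitely many residue characteristics (Proposition~\ref{proptame}). Our main theorem contains Theorem~\ref{th1}.

\begin{thm}
\label{th2}
Let $X$ be a tame smooth projective separably rationally connected variety over $K$. Let $Y$ be the special fiber of a log smooth model of $X$ in the sense of \S\ref{seclog}, for instance of a projective strictly semistable model.
\begin{enumerate}
\item Let $\gamma$ be a log curve on $Y^\dagger$ associated with a curve $\Gamma$, and let $A$ be a finite set of closed points of $\Gamma$. There is a $K$-morphism $f:\Gamma\to X$ such that $f(a)$ specializes to $\gamma(a)$ for all $a\in A$.
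\item The two maps \eqref{logsp} are bijective.
\end{enumerate}
\end{thm}

The proof rests on the following theorem, which does not involve any model.

\begin{thm}
\label{thdisc}
Let $X$ be a tame smooth projective separably rationally connected variety over a complete non-archimedean field $L$ whose value group is nontrivial and countable. Let $f:D\to X^\an$ be an analytic map from an open disc over $L$. Then $f(D(L))$ lies in a single $R$-equivalence class.
\end{thm}

Koll\'ar \cite{Kol99} showed that $R$-equivalence classes are open. Theorem~\ref{thdisc} shows that they contain whole residue classes, which makes his finiteness theorem quantitative.

\begin{cor}
\label{cor2}
Let $X$ be a tame smooth projective separably rationally connected variety over $K$. Let $\sU$ be a smooth quasi-projective $\sO$-scheme with generic fiber $X$. Two points of $\sU(\sO)$ are $R$-equivalent in $X$ if their reductions are equal, or more generally are the images of $0$ and $1$ under a morphism $\A^1_k\to\sU_k$. In particular, if $\sU$ is a weak N\'eron model of $X$, then $\#X(K)/R\leq\#\sU(k)$.
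\end{cor}

Let us describe the argument. Koll\'ar lifts a curve from $Y$ by attaching very free curves of $Y$ until the obstructions vanish. With bad reduction, the components of $Y$ need not contain any very free curve. We work on the Berkovich space $\Gamma^\an$ instead, and only use very free curves of $X$. A log curve lifts locally on $\Gamma^\an$. Two local lifts are close enough for their values to lie on a common disc, so these values are $R$-equivalent by Theorem~\ref{thdisc}. We then glue the lifts along thin annuli, by passing rapidly from one end to the other of a very free curve joining them (Proposition~\ref{patch}).

The same gluing proves Theorem~\ref{thdisc}. Over a circle near the boundary of $D$, the rational curves joining $f$ to a constant exist only as a multivalued family. The main point is to find a rational function $h$ such that this family becomes single-valued for $f\circ h$, while the two given points of $D$ keep rational preimages.

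Gluing at points of type $3$ comes from Mehmeti's version \cite{Meh} of the patching method of Harbater, Hartmann and Krashen \cite{HHK}, which treats rational linear groups. The use of $R$-equivalence to modify a curve locally goes back to Roth and Starr \cite{RS}. Over algebraically closed fields, J.~Xu and Z.~Xu \cite{XX} use an algebraic construction close to our passage along very free curves.

We make no claim about varieties that are not tame. In positive residue characteristic, the existence of a log smooth model is a hypothesis of Theorem~\ref{th2}.

\subsection*{Organization of the text}

Section~\ref{secrem} collects what we need on $R$-equivalence and log special fibers. Section~\ref{secgen} develops the gluing method and proves Theorem~\ref{thdisc}. Theorem~\ref{th2} and the corollaries are proved in Section~\ref{secproof}.

\section{Reminders on $R$-equivalence and log special fibers}
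\label{secrem}

\subsection{$R$-equivalence over complete fields}

A \emph{complete field} is a field that is complete for a nontrivial non-archimedean absolute value. Let $X$ be a smooth projective separably rationally connected variety over a complete field $L$. Recall that $R$-equivalence on $X(L)$ is generated by the relations $g(0)\sim g(\infty)$ for $L$-morphisms $g:\P^1_L\to X$.

Let $M$ be the scheme of very free morphisms $g:\P^1\to X$, that is, of those with $g^*T_X$ ample. It is smooth, and the morphism
$$\ev:M\to X\times X,\qquad g\mapsto(g(0),g(\infty))$$
is smooth and surjective \cite[II.3.5 and IV.3.9]{Kol96}.

\begin{prop}[Koll\'ar]
\label{kollar}
Two points $x,y\in X(L)$ are $R$-equivalent if and only if $(x,y)\in\ev(M(L))$. The $R$-equivalence classes are open in $X(L)$.
\end{prop}

\begin{proof}
Complete fields are large, so the first assertion follows from \cite[Theorem~23]{Kol04} applied to $X\times\P^3$. The second follows because smooth morphisms induce open maps on $L$-points.
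\end{proof}

A finite extension of $L$ is \emph{tamely ramified} if it is separable and fixed by wild inertia. For a Galois extension $L'/L$, this means that for each $\tau\neq1$ in the Galois group there is $\pi\in L'^*$ with $|\tau\pi-\pi|=|\pi|$.

\begin{defn}
The variety $X$ is \emph{tame} if for every complete extension $L'$ of $L$, any two points of $X(L')$ become $R$-equivalent over a finite tamely ramified extension of $L'$.
\end{defn}

\begin{prop}
\label{proptame}
Let $p\geq0$ be the residue characteristic of $L$.
\begin{enumerate}
\item There is an integer $m(X)$ such that $X$ is tame if $p=0$ or $p>m(X)$. One can use the same integer for all fibers of a smooth projective family of separably rationally connected varieties over a noetherian scheme.
\item If $L$ is discretely valued and $X$ has a smooth projective model with separably rationally connected special fiber, then $X$ is tame.
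\end{enumerate}
\end{prop}

\begin{proof}
Let $\sX\to T$ be such a family. The relative evaluation morphism is smooth and surjective. Hence some surjective \'etale morphism of finite type $Z\to\sX\times_T\sX$ factors through it \cite[17.16.3]{EGA}. Let $m$ bound the degrees of the fibers of $Z$. Any two points of a fiber of $\sX$, over any field, become $R$-equivalent over a separable extension of degree at most~$m$. If $p>m$, the Galois closure has degree prime to $p$. This proves~(1).

In~(2), take for $\sX$ the given model. Two $L'$-points define a point of $\sX\times_T\sX$ over the henselian valuation ring of $L'$. It lifts to $Z$ after an unramified extension.
\end{proof}

\subsection{Log special fibers}
\label{seclog}

We return to the notation $\sO,t,K,k$. A \emph{log smooth model} of $X$ will mean a regular projective flat model $\sX$ with special fiber $Y=\sum m_iE_i$, such that the $m_i$ are invertible in $k$ and all nonempty intersections of the $E_i$ are smooth over $k$ of the expected dimension. With the log structure defined by $Y$, it is log smooth over $\sO$ \cite[(3.5)]{Kat}. A dagger denotes a special fiber with the induced log structure. All log morphisms are over $\Spec(k)^\dagger$.

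For a finite extension $L$ of $K$, let $Y^\dagger(L)$ be the set of log morphisms from $\Spec(\sO_L/t)^\dagger$ to $Y^\dagger$. Reduction modulo $t$ defines a locally constant map
$$\spe:X(L)\to Y^\dagger(L).$$

A \emph{curve} is a regular projective integral curve. A \emph{normal crossings model} of a curve $\Gamma$ over $K$ is a regular projective flat model $\sC$ whose special fiber $C$ has strict normal crossings support; the multiplicities are arbitrary. By resolution of two-dimensional schemes \cite{Lip}, any $K$-morphism $\Gamma\to X$ extends to an $\sO$-morphism $\sC\to\sX$ for some such $\sC$.

\begin{defn}
A \emph{log curve} on $Y^\dagger$ associated with $\Gamma$ is a log morphism $\gamma:C^\dagger\to Y^\dagger$, for some normal crossings model of $\Gamma$.
\end{defn}

A closed point $a\in\Gamma$ extends to $\Spec(\sO_{K(a)})\to\sC$. Reducing modulo $t$ and composing with $\gamma$ gives an element $\gamma(a)\in Y^\dagger(K(a))$.

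\begin{lem}
\label{loclift}
Let $\Lambda$ be the ring $\sO_L$, or the completed local ring of $\sC$ at a point of $C$. Every log morphism $\Spec(\Lambda/t)^\dagger\to Y^\dagger$ is the reduction of an $\sO$-morphism $\Spec(\Lambda)\to\sX$.
\end{lem}

\begin{proof}
By log smoothness, a log morphism lifts from $\Lambda/t^j$ to $\Lambda/t^{j+1}$ \'etale locally. The lifts form a torsor under a quasi-coherent sheaf \cite[(3.9)]{Kat}, so they exist globally. All of them land in one affine open subset of $\sX$ carrying a chart. Since $\Lambda$ is $t$-adically complete, we can pass to the limit on functions and on the monoid.
\end{proof}

In particular $\spe$ is surjective. As $\sX$ is regular, its sections meet $Y$ in $Y^\sm$, where the log structure is pulled back from the base. It follows that $Y^\dagger(K)=Y^\sm(k)$.

\begin{defn}
\label{deflog}
The relation $R^\dagger$ on $Y^\sm(k)$ is generated by $\gamma(0)\sim\gamma(\infty)$, where $\gamma$ runs over the log curves associated with $\P^1_K$. The group $\CH_0(Y^\dagger)$ has generators $[y]$, for $L/K$ finite and $y\in Y^\dagger(L)$, and the following relations.
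\begin{enumerate}
\item[(a)] $[y_{L'}]=[L':L]\,[y]$ for every $K$-embedding $L\to L'$ of finite extensions.
\item[(b)] $\sum_a\ord_a(g)\,[\gamma(a)]=0$ for every log curve $\gamma$ associated with a curve $\Gamma$ and every $g\in K(\Gamma)^*$.
\end{enumerate}
\end{defn}

Both objects depend only on $\sO$ and on the log scheme $Y^\dagger$. A morphism $f:\Gamma\to X$ gives rise to a log curve with $\gamma(a)=\spe(f(a))$. Hence $\spe$ induces the maps \eqref{logsp}.

\section{Generalities on analytic maps from curves}
\label{secgen}

In this section, $L$ is a complete field with countable value group, and $X$ is a smooth projective separably rationally connected variety of dimension $n$ over $L$. Analytic spaces are those of Berkovich \cite{Ber90}. We write $\sqrt{|L^*|}$ for the divisible hull of the value group, and $\B^m$ for a closed polydisc centered at $0$ of sufficiently small radius.

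Let $\Gamma$ be a curve over $L$, and let $\xi\in\Gamma^\an$ be a non-rigid point. The local ring $\sO_\xi$ is a henselian valued field with completion $\sH(\xi)$ \cite[\S\S2.3--2.4]{Ber93}. Using \'etale coordinates, one deduces that
\begin{equation}
\label{dense}
Z(\sO_\xi)\text{ is dense in }Z(\sH(\xi))\text{ for every smooth $\sO_\xi$-scheme }Z.
\end{equation}

\subsection{Gluing along very free curves}

We need a standard form of the tubular neighborhood theorem.

\begin{lem}
\label{spray}
Let $V$ be a strictly affinoid space and $Z$ a smooth quasi-projective variety over $L$. Let $f:V\to Z^\an$ be analytic, and let $\delta:\sO_V^m\to f^*T_Z$ be $\sO_V$-linear. There is an analytic map $\Phi:V\times\B^m\to Z^\an$ that restricts to $f$ on $V\times\{0\}$ and has derivative $\delta$ there in the direction of $\B^m$.
\end{lem}

\begin{proof}
There is a torsor $Z'\to Z$ under a vector bundle with $Z'$ affine \cite[Lemme~1.5]{Jou}. As $V$ is affinoid, both $f$ and $\delta$ lift to $Z'$, so we may assume that $Z$ is affine. Let $\Lambda$ be the ring of power series in $b_1,\dots,b_m$ over the Banach algebra $\sO(V)$ that converge near $0$, and set $I=(b_1,\dots,b_m)$. Newton's method shows that the pair $(\Lambda,I)$ is henselian. The data $(f,\delta)$ define a point of $Z(\Lambda/I^2)$. Since $Z$ is smooth and affine, this point lifts to $Z(\Lambda)$ \cite{Elk}.
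\end{proof}

A \emph{cut} of $\Gamma$ consists of nonconstant functions $g_1,\dots,g_s\in L(\Gamma)$, with $s\geq1$, and of positive real numbers $r_1,\dots,r_s$ that are multiplicatively independent modulo $\sqrt{|L^*|}$. The subset $S_j=\{|g_j|=r_j\}$ of $\Gamma^\an$ is the fiber of $g_j$ over a point of type~$3$, so it is finite. The $S_j$ are pairwise disjoint, since $|\sH(\xi)^*|/|L^*|$ has rational rank at most~$1$. Let $S$ be their union.

For $\sigma\in\{-,+\}^s$, let $\Omega_\sigma\subset\Gamma^\an$ be the compact set defined by $|g_j|\leq r_j$ when $\sigma_j=-$ and by $|g_j|\geq r_j$ when $\sigma_j=+$. A point outside $S$ lies in exactly one $\Omega_\sigma$. A point $\xi\in S_j$ lies in exactly two. We denote their indices by $\sigma(\xi,-)$ and $\sigma(\xi,+)$, according to the $j$-th sign.

\begin{prop}
\label{patch}
Fix a cut of $\Gamma$ and a finite set $A$ of closed points of $\Gamma$. For each~$\sigma$, let $f_\sigma$ be an analytic map from an open neighborhood of $\Omega_\sigma$ to $X^\an$. Assume that for every $\xi\in S$, the points $f_{\sigma(\xi,-)}(\xi)$ and $f_{\sigma(\xi,+)}(\xi)$ of $X(\sH(\xi))$ are $R$-equivalent. Then there is an $L$-morphism $f:\Gamma\to X$ such that $f(a)$ is arbitrarily close to $f_\sigma(a)$ in $X(L(a))$, for all $\sigma$ and all $a\in A\cap\Omega_\sigma$.
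\end{prop}

\begin{proof}
\emph{The affinoid cover.} Choose $r_j^-<r_j<r_j^+$ with $r_j^\pm\in\sqrt{|L^*|}$, and set $W_j=\{r_j^-\leq|g_j|\leq r_j^+\}$. Define $V_\sigma\subset\Omega_\sigma\subset V'_\sigma$ by the conditions
$$
\begin{array}{lll}
V_\sigma: & |g_j|\leq r_j^-\text{ if }\sigma_j=-, & |g_j|\geq r_j^+\text{ if }\sigma_j=+,\\[2pt]
V'_\sigma: & |g_j|\leq r_j^+\text{ if }\sigma_j=-, & |g_j|\geq r_j^-\text{ if }\sigma_j=+.
\end{array}
$$
These sets are strictly affinoid because the $g_j$ are finite. To \emph{shrink} will mean to move the $r_j^\pm$ closer to $r_j$. By compactness, $W_j$ and $V'_\sigma$ then run through bases of neighborhoods of $S_j$ and $\Omega_\sigma$.

After shrinking, $f_\sigma$ is defined on $V'_\sigma$, and the $W_j$ are pairwise disjoint and miss $A$. Moreover, $W_j$ is a disjoint union of affinoid neighborhoods $W_\xi$ of the points $\xi\in S_j$, on each of which $|g_l|-r_l$ has constant sign for $l\neq j$. Set $\partial_\xi^\pm=W_\xi\cap\{|g_j|=r_j^\pm\}$. The $V_\sigma$ and the $W_\xi$ cover $\Gamma^\an$, and their only overlaps are $V_{\sigma(\xi,\pm)}\cap W_\xi=\partial_\xi^\pm$. The affinoid $V'_\sigma$ is the union of $V_\sigma$ and of the $W_\xi$ with $\xi\in S\cap\Omega_\sigma$. By Tate's acyclicity theorem, the difference map
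\begin{equation}
\label{tate}
\sO(V_\sigma)\times\prod_{\xi\in S\cap\Omega_\sigma}\sO(W_\xi)\to\prod_{\xi\in S\cap\Omega_\sigma}\sO(V_\sigma\cap W_\xi)
\end{equation}
is therefore surjective.

\smallskip
\emph{Deformations of the pieces.} The bundle $f_\sigma^*T_X$ is globally generated on $V'_\sigma$, and $L$ is infinite. We can thus choose $\delta_\sigma:\sO^n\to f_\sigma^*T_X$ that is an isomorphism at the points of $S\cap\Omega_\sigma$. Let $\Phi_\sigma:V'_\sigma\times\B^n\to X^\an$ be given by Lemma~\ref{spray}.

Fix $\xi\in S$, and abbreviate the indices $\sigma(\xi,\pm)$ to $\pm$. The fiber of $\ev$ over $(f_-,f_+)\in(X\times X)(\sO_\xi)$ is smooth over $\sO_\xi$. It has an $\sH(\xi)$-point by Proposition~\ref{kollar}, hence an $\sO_\xi$-point by \eqref{dense}. After shrinking, we obtain an analytic map $G$ from $W_\xi$ to an affine open subset of $M$, with $\ev\circ G=(f_-,f_+)$. We may also assume that the $\delta_\pm$ are isomorphisms on $W_\xi$, and that each $f_\pm(W_\xi)$ lies in an open subset of $X$ with \'etale coordinates. No further shrinking will take place.

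As $\ev$ is smooth, $\delta_-\oplus\delta_+$ lifts to a map $\sO^{2n}\to G^*T_M$. Let $\Psi_\xi:W_\xi\times\B^{2n}\to M^\an$ be given by Lemma~\ref{spray}, and write $v=(v_-,v_+)$ for the coordinates on $\B^{2n}$. We view $\Psi_\xi(z,v)$ as a rational curve on $X$, and evaluate it near $0$ and near $\infty$. By the inverse function theorem over $\sO(W_\xi)$, there are $n$-tuples $Q_{\xi,\pm}(v,\lambda)$ of convergent power series over $\sO(W_\xi)$ such that, for small $v$ and $\lambda$,
\begin{equation}
\label{ends}
\begin{aligned}
\Psi_\xi(z,v)(\lambda)&=\Phi_-\big(z,\,v_-+Q_{\xi,-}(v,\lambda)\big),\\
\Psi_\xi(z,v)(1/\lambda)&=\Phi_+\big(z,\,v_++Q_{\xi,+}(v,\lambda)\big).
\end{aligned}
\end{equation}
Our choice of derivatives ensures that the entries of $Q_{\xi,\pm}$ lie in the ideal $(\lambda)+(v)^2$.

\smallskip
\emph{The gluing equations.} For each $j$, choose $q_j\geq1$ and $c_j\in L^*$ such that $(r_j^-)^{q_j}<|c_j|<(r_j^+)^{q_j}$. For $N\geq1$ and $\xi\in S_j$, consider the unit
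$$\lambda_\xi=(g_j^{q_j}/c_j)^N\in\sO(W_\xi).$$
As $N\to\infty$, one has $\lambda_\xi\to0$ in $\sO(\partial_\xi^-)$ and $\lambda_\xi^{-1}\to0$ in $\sO(\partial_\xi^+)$. Introduce the Banach spaces
$$E=\prod_\sigma\sO(V_\sigma)^n\times\prod_\xi\sO(W_\xi)^{2n},\qquad F=\prod_\xi\big(\sO(\partial_\xi^-)^n\times\sO(\partial_\xi^+)^n\big).$$
For $u=((b_\sigma),(v_\xi))\in E$ small and $N$ large, define elements of $F$ by
\begin{align*}
\ell(u)&=\big(b_{\sigma(\xi,-)}-v_{\xi,-},\ b_{\sigma(\xi,+)}-v_{\xi,+}\big)_\xi,\\
\rho_N(u)&=\big(Q_{\xi,-}(v_\xi,\lambda_\xi),\ Q_{\xi,+}(v_\xi,\lambda_\xi^{-1})\big)_\xi.
\end{align*}
The continuous linear map $\ell$ is a product of copies of the maps \eqref{tate}, so it is surjective. By the open mapping theorem, there is a constant $\kappa$ such that each $w\in F$ has a preimage of norm at most $\kappa\|w\|$. This constant does not depend on $N$.

Let $\varepsilon>0$ be small enough, and then let $N$ be large enough. Since $Q_{\xi,\pm}\in(\lambda)+(v)^2$, the map $\rho_N$ is $(2\kappa)^{-1}$-Lipschitz on the ball $\|u\|\leq\varepsilon$, and $\|\rho_N(0)\|\leq\varepsilon/\kappa$. Starting with $u_0=0$, we can thus choose $u_{i+1}$ inductively so that
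$$\ell(u_{i+1})=\rho_N(u_i)\qquad\text{and}\qquad\|u_{i+1}-u_i\|\leq2^{-i}\varepsilon.$$
The norm is ultrametric, so the $u_i$ stay in the ball. Their limit $u$ satisfies $\|u\|\leq\varepsilon$ and $\ell(u)=\rho_N(u)$.

By \eqref{ends}, this equation says that the maps $z\mapsto\Phi_\sigma(z,b_\sigma(z))$ on $V_\sigma$ and $z\mapsto\Psi_\xi(z,v_\xi(z))(\lambda_\xi(z))$ on $W_\xi$ agree on the overlaps. They glue to an analytic map $\Gamma^\an\to X^\an$, which comes from a morphism $f$ by GAGA. A point $a\in A\cap\Omega_\sigma$ lies in $V_\sigma$, so $f(a)\to f_\sigma(a)$ as $\varepsilon\to0$.
\end{proof}

\begin{cor}
\label{cover}
Let $(U_i)$ be an open cover of $\Gamma^\an$, and let $f_i:U_i\to X^\an$ be analytic maps. Assume that $f_i(\xi)$ and $f_j(\xi)$ are $R$-equivalent over $\sH(\xi)$ for all $\xi\in U_i\cap U_j$. For each $a$ in a finite set $A$ of closed points, fix $i(a)$ with $a\in U_{i(a)}$. Then there is an $L$-morphism $f:\Gamma\to X$ with $f(a)$ arbitrarily close to $f_{i(a)}(a)$ for all $a\in A$.
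\end{cor}

\begin{proof}
Remove $a$ from $U_i$ for $i\neq i(a)$. The functions $|g|$, for nonconstant $g\in L(\Gamma)$, define the topology of the compact space $\Gamma^\an$. Hence $\Gamma^\an$ is covered by finitely many sets, each defined by finitely many strict inequalities $|g|<r$ or $|g|>r$, such that the corresponding weak inequalities define a subset of some $U_i$. By compactness, this remains true if we relax the inequalities slightly. As $|L^*|$ is countable, we may thus assume that the pairs $(g,r)$ form a cut. A point of $\Omega_\sigma$ satisfies one of our systems of strict inequalities, so all of $\Omega_\sigma$ satisfies the corresponding weak ones. Each $\Omega_\sigma$ therefore lies in some $U_i$, and Proposition~\ref{patch} applies.
\end{proof}

For $r\notin\sqrt{|L^*|}$, let $\eta_r$ be the unique point of the analytic affine line at which the coordinate has absolute value $r$. The field $\sH(\eta_r)$ has the same residue field as $L$, and its value group is $|L^*|\times r^\Z$.

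\begin{cor}
\label{inj}
The map $X(L)/R\to X(\sH(\eta_r))/R$ is injective.
\end{cor}

\begin{proof}
Cut $\P^1_L$ at $\eta_r$, and apply Proposition~\ref{patch} to two constant maps with $A=\{0,\infty\}$. Conclude by the openness of $R$-equivalence classes.
\end{proof}

\subsection{Discs and $R$-equivalence}

When the value group is dense, tame extensions have generators whose discriminant is almost a unit. We use this in the following form.

\begin{lem}
\label{poly}
Assume that $|L^*|$ is dense in $\R_{>0}$. Let $L'/L$ be a finite tamely ramified Galois extension, and let $0<c<1$. There is a nonconstant $P\in L[z]$ with $P(0)=1$ and with the following property. If a complete extension $H$ of $L$ contains an element $z$ with $|P(z)|\leq c$, then $L'$ embeds in $H$ over $L$.
\end{lem}

\begin{proof}
Let $d=[L':L]$, and choose $\varepsilon\in(0,1)$ with $\varepsilon^d>c$. For each $\tau\neq1$ in the Galois group, pick $\pi_\tau\in L'^*$ with $|\tau\pi_\tau-\pi_\tau|=|\pi_\tau|$. We may multiply the $\pi_\tau$ by elements of~$L^*$. By density, we can arrange that $\varepsilon<|\pi_\tau|<1$, and that for each $\nu$ in the Galois group the nonzero numbers $|\nu\pi_\tau-\pi_\tau|$ are pairwise distinct. The unit $\theta=1+\sum_\tau\pi_\tau$ then satisfies
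$$|\nu\theta-\theta|=\max_\tau|\nu\pi_\tau-\pi_\tau|>\varepsilon\qquad\text{for all }\nu\neq1.$$
In particular $L'=L(\theta)$. Let $P$ be the minimal polynomial of $\theta$ divided by its constant term, which is a unit.

Suppose that $|P(z)|\leq c$, and let $\theta'$ be a root of $P$ closest to $z$. Any other root $\theta''$ satisfies $|z-\theta''|\geq|\theta'-\theta''|>\varepsilon$. Hence $|z-\theta'|\leq c/\varepsilon^{d-1}<\varepsilon$. By Krasner's lemma, $\theta'\in H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thdisc}]
Given two distinct points of $D(L)$, choose the coordinate $w$ so that they are $0$ and $1$. Then $D=\{|w|<r_0\}$ with $r_0>1$. Set $x=f(0)$; we must show that $f(1)$ is $R$-equivalent to $x$. Corollary~\ref{inj} lets us replace $L$ by some $\sH(\eta_r)$, and tameness is preserved. We may therefore assume that $|L^*|$ is dense.

Choose $r\in(1,r_0)$ outside $\sqrt{|L^*|}$, and set $H=\sH(\eta_r)$. Since $X$ is tame, the points $f(\eta_r)$ and $x$ of $X(H)$ become $R$-equivalent over a finite tamely ramified extension $H'$ of $H$. Adjoin to $H$ all tamely ramified extensions of $L$ and all $w^{1/e}$ with $e$ invertible in the residue field. The result has a separably closed residue field, and its value group is divisible by all such $e$. It is therefore the maximal tamely ramified extension of $H$. Enlarging $H'$, we may assume that
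$$H'=L'H(w^{1/e}),$$
where $L'/L$ is finite, Galois, tamely ramified, and contains the $e$-th roots of unity.

Let $P$ be given by Lemma~\ref{poly} for $L'$ and $c=r^{-1/e}$, and set $h=P^{-e}:\P^1_L\to\P^1_L$. Consider the cut of $\P^1_L$ defined by $P$ and $c$. The piece $\Omega_+=\{|P|\geq c\}$ contains $\infty$ and~$0$, which $h$ sends to $0$ and $1$. It is mapped by $h$ into $\{|w|\leq r\}\subset D$. Let $f_+=f\circ h$, and let $f_-$ be the constant map $x$.

Let $\xi$ be a point with $|P(\xi)|=c$. Then $h(\xi)=\eta_r$, so $h$ makes $\sH(\xi)$ an extension of~$H$. This extension contains the $e$-th root $1/P$ of $w$, and it contains $L'$ by the choice of~$P$. It thus contains $H'$. Consequently $f_+(\xi)$ and $f_-(\xi)$ are $R$-equivalent over $\sH(\xi)$.

Proposition~\ref{patch} now yields an $L$-morphism $\P^1_L\to X$ whose values at $\infty$ and $0$ are arbitrarily close to $f(0)$ and $f(1)$. As $R$-equivalence classes are open, $f(0)$ and $f(1)$ are $R$-equivalent.
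\end{proof}

\section{Proof of the main theorem}
\label{secproof}

We now prove Theorem~\ref{th2}. Theorem~\ref{th1} follows from it and Proposition~\ref{proptame}.

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $\sX$ be the model, $Y=\sum m_iE_i$ its special fiber, and $n=\dim X$. Fix an embedding $\sX\subset\P^N_\sO$. For a complete extension $L$ of $K$ and points $x,x'\in\P^N(L)$ with homogeneous coordinates of maximal absolute value~$1$, set
$$d(x,x')=\max_{i,j}|x_ix'_j-x_jx'_i|.$$
This is an ultrametric distance. Put $m=\sum m_i$ and $c=|t|^{1-1/m}$, so that $|t|<c\leq1$.

\begin{Step}
\label{step1}
If $|L^*|$ is countable, points $x,x'\in X(L)$ with $d(x,x')<c$ are $R$-equivalent.
\end{Step}

The two points agree modulo the ideal of elements of absolute value $<c$. Let $y\in Y$ be the point underlying their common reduction. Let $z_1,\dots,z_s$ be local equations of the components of $Y$ through $y$, so that $t=u\prod_{i\leq s}z_i^{m_i}$ for a unit $u$. Choose functions $z_{s+1},\dots,z_{n+1}$ that restrict to \'etale coordinates on the intersection of these components.

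The morphism $z$ to $\A^{n+1}_\sO$ is unramified at $y$. Near $y$, it therefore factors as a closed immersion $\sX\subset Z$ followed by an \'etale morphism \cite[18.4.7]{EGA}. Lift $u$ to a unit on $Z$, and set $\varphi=u\prod_{i\leq s}z_i^{m_i}-t$. Since $t,z_1,\dots,z_s$ are part of a regular system of parameters of $Z$ at $y$, the divisor $\{\varphi=0\}$ is regular there. It contains the divisor $\sX$, so the two coincide near $y$.

There is an $i\leq s$ with $0<|z_i(x)|\leq|t|^{1/m}$. At $x$ one has
$$z_i\frac{\partial\varphi}{\partial z_i}=\Big(m_i+\frac{z_i}{u}\frac{\partial u}{\partial z_i}\Big)t,$$
and the factor in parentheses is a unit because $m_i$ is. Hence $|\partial\varphi/\partial z_i(x)|\geq c$. Let $\alpha\in L$ be a partial derivative of $\varphi$ at $x$ of maximal absolute value; then $|\alpha|\geq c$.

The residue class of $x$ in $Z_L^\an$ is the open unit polydisc with coordinates $z-z(x)$. On it, $\varphi$ is a power series over $\sO_L$ without constant term. Substitute $z=z(x)+\alpha v$. The series $\varphi/\alpha^2$ lies in $\sO_L[[v]]$, and one of its linear coefficients equals~$1$. It is therefore part of a system of coordinates on the open polydisc $\{|v|<1\}$. Its zero locus is an open polydisc of dimension $n$ in $X_L^\an$, which contains $x$ and $x'$. Joining these points by a line in this polydisc, we conclude by Theorem~\ref{thdisc}.

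\begin{Step}
\label{step2}
Lifting a log curve locally on $\Gamma^\an$.
\end{Step}

Let $\gamma:C^\dagger\to Y^\dagger$ be a log curve, let $\sC$ be the underlying model of $\Gamma$, and let $\red:\Gamma^\an\to C$ be the reduction map. A point $\xi\in\Gamma^\an$ defines a point of $\sC$ over the valuation ring of $\sH(\xi)$. Reduce it modulo $t$, apply $\gamma$, and lift the result to a point $\tilde x\in\P^N(\sH(\xi))$. For $x\in X(\sH(\xi))$, the number
$$d_\gamma(x)=\max(|t|,d(x,\tilde x))$$
does not depend on $\tilde x$.

If $f:U\to X^\an$ is analytic, with $U\subset\Gamma^\an$ open, then $\xi\mapsto d_\gamma(f(\xi))$ is continuous. Indeed, cover $C$ by finitely many affine open subsets of $\sC$ on whose special fibers $\gamma$ takes values in a standard chart of $\P^N$. Lifting the coordinates of $\gamma$ gives an analytic choice of $\tilde x$ over each of their inverse images by $\red$. These inverse images form a finite closed cover of $\Gamma^\an$.

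We claim that every $\xi\in\Gamma^\an$ has an open neighborhood $U$ carrying an analytic map $f:U\to X^\an$ with $d_\gamma\circ f<c$.

Suppose first that $\red(\xi)$ is a closed point $q$. The set $U_q=\red^{-1}(q)$ is open, and the elements of $\widehat\sO_{\sC,q}$ define analytic functions on it. Lemma~\ref{loclift} therefore provides $f_q:U_q\to X^\an$ with $d_\gamma\circ f_q=|t|$. Moreover
\begin{equation}
\label{values}
\spe(f_q(a))=\gamma(a)\qquad\text{for all closed points $a$ of $\Gamma$ in }U_q.
\end{equation}

Suppose next that $\red(\xi)$ is a generic point $q$ of $C$. Then $\sH(\xi)$ is the fraction field of $\widehat\sO_{\sC,q}$, so Lemma~\ref{loclift} provides $x\in X(\sH(\xi))$ with $d_\gamma(x)=|t|$. By \eqref{dense}, we may assume that $x\in X(\sO_\xi)$. It then extends to an analytic map $f$ near $\xi$. Since $|t|<c$, continuity gives $d_\gamma\circ f<c$ on a neighborhood of $\xi$. This proves the claim.

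\begin{Step}
Gluing the local lifts.
\end{Step}

Let $f$ and $f'$ be two of the maps of Step~\ref{step2}, both defined at $\xi$. Then $d(f(\xi),f'(\xi))<c$. The value group of $\sH(\xi)$ is countable, so Step~\ref{step1} shows that $f(\xi)$ and $f'(\xi)$ are $R$-equivalent over $\sH(\xi)$. By Corollary~\ref{cover}, there is a $K$-morphism $\Gamma\to X$ whose value at each $a\in A$ is arbitrarily close to $f_{\red(a)}(a)$. As $\spe$ is locally constant, assertion~(1) follows from \eqref{values}.

\begin{Step}
Inverting the specialization maps.
\end{Step}

Let $L/K$ be finite. Every $y\in Y^\dagger(L)$ has a lift $\tilde y\in X(L)$ by Lemma~\ref{loclift}. Two lifts are at distance at most $|t|$. By Step~\ref{step1}, the class of $\tilde y$ in $X(L)/R$ depends only on $y$.

Take $L=K$, and let $\gamma$ be a log curve associated with $\P^1_K$. Assertion~(1) with $A=\{0,\infty\}$ shows that $\gamma(0)$ and $\gamma(\infty)$ have $R$-equivalent lifts. Hence $y\mapsto\tilde y$ defines a map $Y^\sm(k)/R^\dagger\to X(K)/R$, which is inverse to specialization.

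For arbitrary $L$, let $\psi(y)\in\CH_0(X)$ be the push-forward of the class of $\tilde y$ in $\CH_0(X_L)$. It is well defined, and it respects relation~(a) of Definition~\ref{deflog}. Given $\gamma$ and $g$ as in~(b), apply assertion~(1) to the support of the divisor of $g$. The resulting morphism $f$ satisfies
$$\sum_a\ord_a(g)\,\psi(\gamma(a))=f_*\operatorname{div}(g)=0\quad\text{in }\CH_0(X).$$
We obtain a homomorphism $\psi:\CH_0(Y^\dagger)\to\CH_0(X)$ with $\psi\circ\spe=\mathrm{id}$. Finally, let $P\in X$ be the closed point underlying $\tilde y$. Then $\spe(\psi(y))=[L:K(P)]\,[\spe(P)]=[y]$ by~(a). This proves assertion~(2).
\end{proof}

It remains to prove the two corollaries.

\begin{proof}[Proof of Corollary~\ref{cor1}]
Let $I_i$ be the ideal sheaf of $E_i$ in $\sX$. The log scheme $Y^\dagger$ over $\Spec(k)^\dagger$ is determined by the line bundles $I_i/tI_i$ on $Y$, their maps to $\sO_Y$, and the trivialization of $\bigotimes(I_i/tI_i)^{\otimes m_i}=(t)/(t^2)$ by $t$. Since $t^2\in tI_i$, these data depend only on $\sX$ modulo $t^2$. Apply Theorem~\ref{th1} to $\sX$ and $\sX'$.
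\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
As $\sU$ is smooth, the residue class of a point of $\sU(k)$ is an open polydisc. By Theorem~\ref{thdisc}, points with the same reduction are $R$-equivalent.

Now let $\gamma:\A^1_k\to\sU_k$ be a morphism. Let $\sU'\to\sU$ be a torsor under a vector bundle with $\sU'$ affine \cite[Lemme~1.5]{Jou}, and lift $\gamma$ to $\sU'_k$. The ring $\Lambda$ of series in $\sO[[w]]$ with radius of convergence $>1$ is henselian along $t$, and $\Lambda/t=k[w]$. By \cite{Elk}, $\gamma$ lifts to a point of $\sU'(\Lambda)$. This gives an analytic map to $X^\an$ from an open disc of radius $>1$, whose values at $0$ and $1$ reduce to $\gamma(0)$ and $\gamma(1)$. Theorem~\ref{thdisc} applies again. The last assertion holds because $\sU(\sO)=X(K)$ for a weak N\'eron model.
\end{proof}

\begin{ex}
\label{example}
Let $K=\R((t))$, and let $X$ be the Ch\^atelet surface
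$$x^2+y^2=(z^2-t^2)(1-z^2).$$
Its conic bundle model over $\P^1_\sO$ is singular only at the ordinary double point $x=y=z=t=0$. Blowing up this point gives a strictly semistable model. Its special fiber $Y$ has two components, which meet along a conic isomorphic to $\P^1_\R$.

The real points of $Y^\sm$ are those of two disjoint open subsets, one in each component, both isomorphic to the two-sheeted hyperboloid $u^2+v^2+1=s^2$. Any two points of one sheet lie on a parabola, and the point at infinity of this parabola is a real point of the conic. Hence $Y(\R)/R$ is a single point, and Corollary~\ref{cor2} shows that $X(K)/R$ has at most four elements.

Over each of the two real closures of $K$, the function $z$ has no zero or pole on the points of $X$. Its sign is therefore constant on $R$-equivalence classes. These two signs distinguish the four points $(0,0,\pm1)$ and $(0,0,\pm t)$. Thus $X(K)/R$ has exactly four elements.
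\end{ex}

\end{document}
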